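# Orthogonal factorizations and leverage scores without a condition number

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the bit complexity of factorizing an integer matrix and of estimating its statistical leverage scores. Fast numerical algorithms for these problems need a working precision of about $\log\kappa$ bits, where $\kappa$ is the condition number. For a matrix with $d$ columns, this can be $d$ times the length of the input entries. We remove this dependence. The QR, Cholesky and LU factors can be computed with small *forward* error, and all their pivots exactly, at essentially the bit cost of one matrix multiplication. The main tool is an exact compression scheme for Schur complements. We also obtain input-sparsity algorithms for leverage scores, rank estimation, column subset selection and least squares. None of the bounds depends on the conditioning of the input.

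## 1. Introduction

This work concerns the cost of computing orthonormal bases and leverage scores when the input may be arbitrarily close to rank deficient. The *leverage scores* of an $n\times d$ matrix $A$ are the diagonal entries $\theta_i$ of the hat matrix
$$H=A(A^\top A)^\dagger A^\top .$$
If $A$ has full column rank and $A=QR$, they are the squared row norms of $Q$.

The fast estimators of [4, 7, 15] construct an "orthogonalizer" from a sketch of $A$ and apply it to the rows. Sobczyk and Gallopoulos [18] combine this approach with rank revealing factorizations in order to treat nearly rank deficient matrices. These analyses count arithmetic operations. On nearly rank deficient input, however, each operation is expensive, because the precision must grow with $\log\kappa$. The same factor appears in the bit complexity of fast stable factorizations [6] and of input-sparsity regression [9].

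Exact linear algebra avoids this factor for a single linear system or determinant [20], and for the Smith form [3]. A factorization is a different matter: it involves $d$ nested linear systems, and its exact entries can occupy $d$ times as many bits as the input. We show that the factor can be avoided there too.

### 1.1 Notation

Throughout, $A\in\mathbb Z^{n\times d}$ with $n\ge d$, and $A$ has no zero rows. We write $\mathtt{nnz}(A)$ for its number of nonzeros and, following [18], $\mathtt{nnz}_2(A)=\sum_i\mathtt{nnz}(A_{i,:})^2$. The $j$-th largest singular value is $\sigma_j$, and $\kappa$ is the ratio of the extreme nonzero singular values.

The 2-norm is $\|X\|$, and $|X|$ is the largest modulus of an entry. An integer matrix has *length* at most $\ell$ if $|X|\le2^\ell$. The input has length at most $\ell$, where $\ell\ge\log_2(2n)$. We write $X\equiv Y$ if $X-Y$ is an integer matrix, and $\langle X\rangle$ for the matrix congruent to $X$ with entries in $[-\frac12,\frac12)$.

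All costs are in bit operations. We fix any $\omega>2$ such that $d\times d$ integer matrices can be multiplied in $O(d^\omega)$ ring operations, and put $\tilde O(f)=f\cdot(nf)^{o(1)}$. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any fixed $c$. A run that exceeds its time bound is stopped and counts as a failure.

### 1.2 Contributions

Table 1 summarizes the results. Since $\log\kappa$ can be $\Theta(d\ell)$, the worst-case saving is a factor of up to $d$.

**Table 1.** Bit complexity for $p$ bits of accuracy, or for relative error $\epsilon$. The middle column gives the best bounds we know of. Numerical algorithms are run at sufficient precision, and $\mathtt{nnz}=\mathtt{nnz}(A)$.

| Problem | Previous | This paper |
|---|---|---|
| QR with forward error $2^{-p}$ | $\tilde O(nd^{\omega-1}(\ell+p+\log\kappa))$ [6] | $\tilde O(nd^{\omega-1}(\ell+p))$ |
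| All leading principal minors, exactly | $\tilde O(d^{\omega+1}\ell)$, by modular elimination | $\tilde O(d^\omega\ell)$ |
| All leverage scores | $\tilde O((\mathtt{nnz}/\epsilon^2+d^\omega)(\ell+\log\kappa))$, from [4, 9, 15] | $\tilde O((\mathtt{nnz}/\epsilon^2+d^\omega)\ell)$ |
| Least squares | $\tilde O((d^\omega+p^2(\mathtt{nnz}+d^2))(\ell+\log\kappa))$ [9] | $\tilde O((d^\omega+p(\mathtt{nnz}+d^2))(\ell+p))$ |

**Factorizations.** Our main result is Theorem 5.1. It carries out Gaussian elimination in the bit complexity of matrix multiplication, returning every pivot exactly and every eliminated row to relative error $2^{-p}$. In particular, it computes the true Gram–Schmidt vectors of $A$ to $p$ bits (Corollary 5.2). This task is at least as hard as multiplying integer matrices (Proposition 5.3).

The key step is Theorem 4.3. An $m\times m$ block of a Schur complement can take $m^2d\ell$ bits to write down. We represent it exactly by an integer matrix of order $O(m)$ whose entries have about $d\ell/m$ bits. As the recursion descends, the precision therefore grows only about as fast as the dimension shrinks.

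**Leverage scores.** Theorem 6.2 estimates all leverage scores to relative error in input-sparsity time, for input of any rank. The entries of an orthogonalizer may be enormous, but only their residues modulo 1 are needed.

**Rank estimation and column subset selection.** Theorem 6.3 estimates all singular values within a factor of two in $\tilde O((\mathtt{nnz}(A)+d^\omega)\ell)$ bit operations. At the same cost it selects $k$ columns with a guarantee of the same order as that of [18], whose algorithm uses $O(\mathtt{nnz}(A)+d^4)$ arithmetic operations.

**Least squares preconditioning.** Theorem 7.1 solves least squares problems to high accuracy relative to the optimal residual, even when that residual is exponentially small.

## 2. Basic properties

We first show why backward stability does not suffice. We then introduce the representation used by our algorithms.

### 2.1 The "curse" of the precision

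Let $T$ be the $d\times d$ bidiagonal matrix with ones on the diagonal and $-2^\ell$ above it. Let $A$ be $T$ with its last row repeated. Then $\theta_{d+1}=1/2$.

The first row of $T^{-1}$ is $(1,2^\ell,\dots,2^{(d-1)\ell})$. Replace the zero entry $A_{d+1,1}$ by $-2^{-(d-1)\ell}$. The last row of $AT^{-1}$ becomes $-(2^{-(d-1)\ell},\dots,2^{-\ell},0)$, and $\theta_{d+1}$ falls below $4^{-\ell}$.

A backward error bound therefore determines the leverage scores, or $Q$, only when it is exponentially small in $d\ell$. Every exact orthogonalizer of this matrix also has an entry with $\Omega(d\ell)$ bits before the binary point.

### 2.2 Realizations of rational matrices

**Definition 2.1.** An integer matrix $K=\begin{pmatrix}K_{11}&K_{12}\\K_{21}&K_{22}\end{pmatrix}$, with $K_{22}$ nonsingular or empty, *realizes* the possibly rectangular matrix
$$Y=K_{11}-K_{12}K_{22}^{-1}K_{21}.$$
It is an *$(N,B)$-realization* if it has at most $N$ rows, at most $N$ columns, and length at most $B$, where $B\ge\log_2(2N)$.

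**Lemma 2.2.**

1. If $Y$ has an $(N,B)$-realization, so does every submatrix and every Schur complement of $Y$.
2. A matrix built from a bounded number of matrices with $(N,B)$-realizations, by a bounded number of transpositions, block assemblies, sums, products and inversions, has an $(O(N),O(B))$-realization.

The new realizations can be written down in $\tilde O(N^2B)$ operations.

*Proof.* For a submatrix, delete rows and columns of $K$. For a Schur complement, move the pivot rows and columns into $K_{22}$ and use the quotient property of Schur complements. For a transpose, transpose $K$.

For a block matrix, put the blocks $K_{11}$ in their positions, arrange the blocks $K_{22}$ block diagonally, and border them with the corresponding $K_{12}$ and $K_{21}$. Finally, $Y_1-Y_2Y_4^{-1}Y_3$ is a Schur complement of $\begin{pmatrix}Y_1&Y_2\\Y_3&Y_4\end{pmatrix}$. This covers sums, products and inverses. ∎

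## 3. Tools from exact and randomized linear algebra

### 3.1 The fractional part of the inverse

We use the following result of Birmpilis, Labahn and Storjohann. It computes the outer product adjoint formula of [21].

**Theorem 3.1** ([3, §9]). Let $K\in\mathbb Z^{N\times N}$ be nonsingular and of length at most $B$, where $B\ge\log_2(2N)$. A Las Vegas algorithm computes, in $\tilde O(N^\omega B)$ operations, the invariant factors $s_1\mid s_2\mid\dots\mid s_N$ of $K$ and vectors $u_j,v_j\in\{0,\dots,s_j-1\}^N$ such that
$$K^{-1}\equiv\sum_{j=1}^N\frac{v_ju_j^\top}{s_j}.$$

By Hadamard's inequality, $\sum_j\log_2s_j=\log_2|\det K|=O(NB)$. A single system $Kx=y$, with $y$ of length $O(B)$, can be solved exactly at the same cost [20].

### 3.2 Sketching

**Theorem 3.2** ([5]). There is a random matrix $S$ with entries in $\{0,\pm1\}$, with $O(d\log n)$ rows and $\zeta=O(\log n)$ nonzeros per column, such that for any fixed $A$, w.h.p.
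$$0.9\|Ax\|\le\zeta^{-1/2}\|SAx\|\le1.1\|Ax\|\qquad\text{for all }x.$$

We always write $G=(SA)^\top SA$. This matrix has length $O(\ell)$ and costs $\tilde O((\mathtt{nnz}(A)+d^\omega)\ell)$ operations to form. W.h.p. it has the same null space as $A$.

Fast elimination on $G$ modulo a random prime with $O(\log(n\ell))$ bits [12] then gives the rank of $A$ and its *column rank profile*, the lexicographically first column basis. The answer is correct unless the prime divides one fixed nonzero minor, so it is correct w.h.p.

### 3.3 Random integer matrices

A *probe* is a matrix with independent entries uniform on $\{1,\dots,D\}$, where $D$ is a sufficiently large fixed power of $n$.

**Lemma 3.3.** Let $V\in\mathbb R^{m\times k}$ have orthonormal columns, and let $\Omega$ be an $m\times k$ probe. Then $\mathbb P[\sigma_k(V^\top\Omega)<1]\le3m^2/D$.

*Proof.* If $\sigma_k(V^\top\Omega)<1$, some column $j$ of $V^\top\Omega$ is within distance $\sqrt k$ of the span of the others. Fix the other columns and a unit vector $w$ orthogonal to them. Then $|(Vw)^\top\Omega_{:,j}|\le\sqrt k$.

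The unit vector $Vw$ has a coordinate of modulus at least $m^{-1/2}$. Given the other entries of $\Omega_{:,j}$, at most $2\sqrt{km}+1\le3m$ values of the corresponding entry satisfy the inequality. Take a union bound over $j$. ∎

## 4. Compressing Schur complements

### 4.1 Splitting long denominators

The denominators in Theorem 3.1 can have very different lengths. The next lemma balances them. It is a form of partial linearization [3, 10].

**Lemma 4.1.** Let $u_j,v_j\in\{0,\dots,s_j-1\}^m$ for $j\le J$, with $\sum_j\log_2s_j\le h$, and let $\beta\ge1$ be an integer. There are $T\le J+h/\beta$ and integer matrices $V$, $C$, $W$ of sizes $m\times T$, $T\times T$, $T\times m$ with these properties:

- $C$ is nonsingular, and $Z=C^{-1}W$ has entries in $[0,1)$;
- $\sum_jv_ju_j^\top/s_j\equiv VZ$;
- $|V|,|C|\le2^\beta$ and $|W|\le(T+1)2^\beta$.

These matrices, and the first $q$ bits of every entry of $Z$, can be computed in $\tilde O(mT(\beta+q))$ operations.

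*Proof.* Consider one term $vu^\top/s$. Let $s$ have $t\le1+(\log_2s)/\beta$ digits in base $2^\beta$, and put $x=(1,2^\beta,\dots,2^{(t-1)\beta})^\top$. Let the rows of $V$ hold the digits of the entries of $v$, so that $Vx=v$.

Let the first row of $C$ hold the digits of $s$, and let its other rows be $e_{a+1}^\top-2^\beta e_a^\top$ for $a<t$. Then $Cx=se_1$. The last $t-1$ rows of $C$ have null space $\operatorname{span}(x)$, so $C$ is nonsingular.

Let $Z$ be the entrywise fractional part of $xu^\top/s$, and put $W=CZ$. Since $C$ and $V$ are integer matrices,
$$W\equiv Cxu^\top/s=e_1u^\top\equiv0,\qquad VZ\equiv vu^\top/s .$$
Thus $W$ is an integer matrix, and $|W|\le(t+1)2^\beta$.

The rows of $Z$ are shifts of the binary expansion of $u^\top/s$. One division per entry of $u$ gives all of them to $\max\{q,\beta+O(\log(2t))\}$ bits. Multiplying by $C$, which has fewer than $3t$ nonzeros, and rounding gives $W$.

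For the whole sum, concatenate the matrices $V$, stack the matrices $W$, and make $C$ block diagonal. ∎

### 4.2 Evaluating bounded quantities

A bounded number is determined by its residue modulo a larger number. So a bounded product can be evaluated without the leading bits of its factors.

**Lemma 4.2.** Let $K$ be as in Theorem 3.1, and let $t,q\ge1$ be integers. In $\tilde O(N^\omega(B+t+q))$ operations one can compute a matrix $\Phi$, with $q$-bit entries in $[0,1)$, that has the following property. If $X,X'$ are integer matrices with
$$|XK^{-1}X'|\le2^{t-2},\qquad\eta:=N^2\,|X|\,|X'|\,2^{-q}<\tfrac14,$$
then
$$\big|XK^{-1}X'-2^t\langle X\Phi X'\rangle\big|\le2^t\eta .$$
In particular, if $Y$ has an $(N,B)$-realization and $|Y|\le1$, then $Y$ can be computed to $p$ bits in $\tilde O(N^\omega(B+p))$ operations.

*Proof.* Apply Theorem 3.1 to $2^tK$. Then apply Lemma 4.1 with $\beta=\lceil B+t\rceil$, which gives $T=O(N)$. Multiply $V$ by a truncation of $Z$ to $q+\beta+O(\log(2N))$ bits, round, and reduce modulo 1. The result $\Phi$ satisfies $(2^tK)^{-1}\equiv\Phi+\Delta$ with $|\Delta|\le2^{-q}$. Hence
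$$X\Phi X'\equiv2^{-t}XK^{-1}X'-X\Delta X' .$$
The entries on the right have modulus less than $1/2$, so the right side equals $\langle X\Phi X'\rangle$.

For the last statement, apply this to $K_{12}K_{22}^{-1}K_{21}$, whose entries have modulus at most $2^B+1$. ∎

### 4.3 Trading dimension for precision

**Theorem 4.3.** Let $Y$ be an $m_1\times m_2$ matrix given by an $(N,B)$-realization, and put $\mu=m_1+m_2$. A $(6\mu,\,O(NB/\mu))$-realization of $Y$ can be computed in $\tilde O(N^\omega B)$ operations. The constant in the length bound is absolute.

*Proof.* The matrix $Y$ may be huge, so we first pass to a bounded one. Put
$$\Gamma=\begin{pmatrix}I&Y\\-Y^\top&I\end{pmatrix}.$$
Since $\Gamma-I$ is skew-symmetric, $\|\Gamma^{-1}\|\le1$. By Lemma 2.2, $\Gamma$ is realized by a square matrix $K'$ of order $N'=O(N)$ and length $O(B)$. This matrix is nonsingular, and $\Gamma^{-1}$ is the leading $\mu\times\mu$ block of its inverse.

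Apply Theorem 3.1 to $K'$, and keep the first $\mu$ coordinates of each vector. This gives
$$\Gamma^{-1}\equiv\sum_{j=1}^{N'}\frac{v_ju_j^\top}{s_j},\qquad\sum_j\log_2s_j\le h,$$
where we take $h=\Theta(NB)$. Put $\beta=\lceil h/\mu\rceil$. Since $\mu\le2N$, we have $\beta=O(NB/\mu)$.

Next we reduce the number of terms. If $N'>\mu$, let $s=s_{N'-\mu}$. The last $\mu$ invariant factors are multiples of $s$, so $\log_2s\le h/\mu$. The earlier ones divide $s$. Their terms therefore sum to $P/s$, where
$$P=\sum_{j\le N'-\mu}(s/s_j)\,v_ju_j^\top\in\mathbb Z^{\mu\times\mu}.$$
This is a product of a $\mu\times O(N)$ matrix and an $O(N)\times\mu$ matrix, both of length at most $\beta$. It costs $\tilde O(N\mu^{\omega-1}\beta)$, which is within $\tilde O(N^\omega B)$.

Reduce $P$ modulo $s$, and write $P/s$ as a sum of $\mu$ terms, one for each row. Now $\Gamma^{-1}$ is congruent to a sum of at most $2\mu$ terms, and the logarithms of their denominators sum to at most $2h$.

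Lemma 4.1 gives $V,C,W$ with $T\le4\mu$ such that
$$E=\Gamma^{-1}-VC^{-1}W$$
is an integer matrix. Moreover, $|E|\le1+T2^\beta$. To find $E$, compute $\Gamma^{-1}$ to within $1/8$ by Lemma 4.2, compute $VZ$ to within $1/8$ in $\tilde O(\mu^\omega\beta)$ operations, and round the difference. Both steps are within the stated cost.

Finally, consider
$$K''=\begin{pmatrix}0&-I&0\\I&E&-V\\0&W&C\end{pmatrix}.$$
Eliminating $C$ leaves $\begin{pmatrix}0&-I\\I&\Gamma^{-1}\end{pmatrix}$, and eliminating $\Gamma^{-1}$ leaves $\Gamma$. So $K''$ realizes $\Gamma$. Its order is $2\mu+T\le6\mu$. Its length is $O(\beta+\log\mu)=O(NB/\mu)$, because $\log_2\mu\le B\le2NB/\mu$. Since $Y$ is a submatrix of $\Gamma$, the theorem follows. ∎

## 5. Factorization algorithms

### 5.1 Gaussian elimination

Let $M\in\mathbb Z^{d\times d}$ have nonzero leading principal minors, and write $M=LU$ with $L$ unit lower triangular. Let $X\in\mathbb Z^{d\times n}$ have rank $d$. Elimination on $(M,\ X)$ produces $(U,\ L^{-1}X)$. We approximate every row of $L^{-1}X$, however large or small it is. Each output row is stored as a fixed-point vector times a power of two.

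Fix a large constant $g$, to be chosen below. Form a tree with root $\{1,\dots,d\}$ by splitting each interval of size $m>1$ into at most $g$ intervals of size at most $\lceil m/g\rceil$.

For a node $\mathcal I=\{a+1,\dots,a+m\}$, eliminate the first $a$ pivots of $(M,\ X)$. Let $M_{\mathcal I}$ be the diagonal block of the result indexed by $\mathcal I$. Let $X_{\mathcal I}$ consist of the rows $\mathcal I$ of its $X$ part. Three facts follow from the definitions.

- $X_{\mathcal I}$ has rank $m$.
- At a leaf $\{j\}$, $M_{\mathcal I}=U_{j,j}$ and $X_{\mathcal I}$ is row $j$ of $L^{-1}X$.
- If $\mathcal J$ is a child of $\mathcal I$, then $(M_{\mathcal J},\ X_{\mathcal J})$ is a submatrix of the Schur complement of a leading block of $M_{\mathcal I}$ in $(M_{\mathcal I},\ X_{\mathcal I})$. This operation commutes with multiplying the $X$ part on the right.

The matrices $X_{\mathcal I}$ are too wide to keep exactly, so we keep square sketches of them. Draw independent probes $\Omega_{\mathcal J}$, of size $n\times d$ at the root and $|\mathcal I|\times|\mathcal J|$ at a child $\mathcal J$ of $\mathcal I$. Define
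$$E_{\mathcal J}=E_{\mathcal I}\Omega_{\mathcal J},\qquad P_{\mathcal J}=X_{\mathcal J}E_{\mathcal I},\qquad F_{\mathcal J}=(P_{\mathcal J}\Omega_{\mathcal J})^{-1}P_{\mathcal J},\qquad\Psi_{\mathcal J}=F_{\mathcal J}\Psi_{\mathcal I}.$$
When $\mathcal J$ is the root, read $E_{\mathcal I}=\Psi_{\mathcal I}=I_n$. Finally, put
$$Y_{\mathcal J}=(M_{\mathcal J},\ X_{\mathcal J}E_{\mathcal J})=(M_{\mathcal J},\ P_{\mathcal J}\Omega_{\mathcal J}).$$

> **Algorithm 1.** Elimination with compressed Schur complements.
>
> 1. Set $q=p+O(\log^2n)$. At the root, form $Y$ exactly and compute $\Psi$ to $q$ bits by Lemma 4.2.
> 2. From the root downwards, for each node $\mathcal I$ and each child $\mathcal J$:
>    - Derive realizations of $F_{\mathcal J}$ and $Y_{\mathcal J}$ from that of $Y_{\mathcal I}$ (Lemma 2.2).
>    - Compute $F_{\mathcal J}$ to $q$ bits (Lemma 4.2). Form $\Psi_{\mathcal J}=F_{\mathcal J}\Psi_{\mathcal I}$ and round it to $q$ bits.
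>    - Compress the realization of $Y_{\mathcal J}$ (Theorem 4.3).
> 3. At each leaf $\{j\}$, evaluate $Y_{\{j\}}=(U_{j,j},\ \gamma_j)$ exactly. Return $U_{j,j}$ and a rounding of $\gamma_j\Psi_{\{j\}}$.

We can now state the main result.

**Theorem 5.1.** Let $M$ and $X$ be as above, of length at most $\ell$. W.h.p., Algorithm 1 returns all pivots $U_{j,j}$ exactly, and every row of $L^{-1}X$ with relative error at most $2^{-p}$ in the 2-norm. It uses
$$\tilde O\big(nd^{\omega-1}(\ell+p)\big)$$
bit operations. The pivots alone, and all leading principal minors of $M$, can be computed exactly in $\tilde O(d^\omega\ell)$ bit operations.

*Proof.* *Correctness.* We claim that, w.h.p., at every node $\mathcal J$,
$$X_{\mathcal J}E_{\mathcal J}\text{ is nonsingular},\qquad\|F_{\mathcal J}\|\le1,\qquad X_{\mathcal J}=(X_{\mathcal J}E_{\mathcal J})\Psi_{\mathcal J}.\tag{5.1}$$

Suppose that (5.1) holds at the parent $\mathcal I$. The rows of $X_{\mathcal J}$ are linear combinations of the rows of $X_{\mathcal I}=X_{\mathcal I}E_{\mathcal I}\Psi_{\mathcal I}$. Hence
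$$X_{\mathcal J}=X_{\mathcal J}E_{\mathcal I}\Psi_{\mathcal I}=P_{\mathcal J}\Psi_{\mathcal I}.$$
At the root this identity is trivial. It shows that $P_{\mathcal J}$ has full row rank.

Write $P_{\mathcal J}=CV^\top$, where $C$ is nonsingular and $V$ has orthonormal columns. The matrix $V$ does not depend on $\Omega_{\mathcal J}$. By Lemma 3.3, w.h.p. the smallest singular value of $V^\top\Omega_{\mathcal J}$ is at least 1. Then $X_{\mathcal J}E_{\mathcal J}=P_{\mathcal J}\Omega_{\mathcal J}$ is nonsingular, and
$$F_{\mathcal J}=(V^\top\Omega_{\mathcal J})^{-1}V^\top$$
has norm at most 1. The possibly ill-conditioned factor $C$ has cancelled. Also,
$$X_{\mathcal J}=P_{\mathcal J}\Psi_{\mathcal I}=(P_{\mathcal J}\Omega_{\mathcal J})F_{\mathcal J}\Psi_{\mathcal I}=(X_{\mathcal J}E_{\mathcal J})\Psi_{\mathcal J}.$$
A union bound over the fewer than $2d$ nodes proves the claim.

*Accuracy.* At a leaf, (5.1) says that row $j$ of $L^{-1}X$ equals $\gamma_j\Psi_{\{j\}}$. It also gives $\Psi_{\{j\}}E_{\{j\}}=1$. Since $E_{\{j\}}$ is a product of $O(\log n)$ probes,
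$$\|\Psi_{\{j\}}\|\ge1/\|E_{\{j\}}\|\ge2^{-O(\log^2n)}.$$
On the other hand, $\Psi_{\{j\}}$ is a product of $O(\log n)$ matrices of norm at most 1. It is therefore computed with error $O(2^{-q}n\log n)$. Our choice of $q$ gives relative error $2^{-p}$.

*Cost.* Let $B_0=O(\ell)$, with $B_0\ge\log_2(36n)$, bound the lengths of the probes and of $Y$ at the root. Step 1 costs $\tilde O(nd^{\omega-1}(\ell+q))$.

We claim that there is an absolute constant $c\ge1$, independent of $g$, such that a node $\mathcal I$ of size $m$ at depth $t$ holds an $(18m,B_{\mathcal I})$-realization of $Y_{\mathcal I}$ with
$$B_{\mathcal I}=c^t\,dB_0/m.\tag{5.2}$$
This is true at the root. For a child $\mathcal J$ of size $m'$, Lemma 2.2 gives $(O(m),O(B_{\mathcal I}))$-realizations of $F_{\mathcal J}$ and $Y_{\mathcal J}$, with absolute constants. The matrix $Y_{\mathcal J}$ is $m'\times2m'$, so Theorem 4.3 returns an $(18m',O(mB_{\mathcal I}/m'))$-realization. This proves (5.2).

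For each child, evaluation and compression cost $\tilde O(m^\omega(B_{\mathcal I}+q))$. This also covers step 3 when the child is a leaf. The product $F_{\mathcal J}\Psi_{\mathcal I}$ costs $\tilde O(nm^{\omega-1}q)$.

There are at most $g^t$ internal nodes at depth $t$, each of size $m\le\lceil d/g^t\rceil\le2d/g^t$. Their total cost is
$$\tilde O\Big(g^{t+1}(d/g^t)^{\omega-1}\big(c^tdB_0+nq\big)\Big)=\tilde O\Big(\big(c\,g^{2-\omega}\big)^td^\omega\ell+nd^{\omega-1}q\Big).$$
Choose $g$ so that $g^{\omega-2}\ge c$. Summing over the $O(\log d)$ levels gives the bound.

For the pivots alone, omit $X$ and the probes. The leading minors are the successive products of the pivots. They are integers with $O(d\ell)$ bits, so forming them costs a further $\tilde O(d^2\ell)$. ∎

### 5.2 LU, Cholesky and QR factors

**Corollary 5.2.** The following can be computed w.h.p.

1. For $M$ as above, in $\tilde O(d^\omega(\ell+p))$ operations: every row of $U$ and $L^{-1}$, and every column of $L$ and $U^{-1}$, to relative error $2^{-p}$. For positive definite $M$, this gives the Cholesky factor.
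2. For $A=QR$ of full column rank, with $R_{j,j}>0$, in $\tilde O(nd^{\omega-1}(\ell+p))$ operations: every $R_{j,j}^2$ exactly, and every column of $Q$, row of $R$ and column of $R^{-1}$ to relative error $2^{-p}$.

*Proof.* For (1), take $X=M$ and $X=I$. Repeat for $M^\top$, and rescale by the known pivots.

For (2), take $M=A^\top A$ and let $\Delta=\operatorname{diag}(R)$. Then $L=R^\top\Delta^{-1}$ and $U_{j,j}=R_{j,j}^2$. The choices $X=A^\top$, $M$ and $I$ give $L^{-1}X=\Delta Q^\top$, $\Delta R$ and $\Delta R^{-\top}$ respectively. ∎

If $A$ is rank deficient, apply (2) to its column rank profile. This gives all nonzero Gram–Schmidt vectors of $A$.

The exponent in (2) cannot be lowered without improving matrix multiplication.

**Proposition 5.3.** The product of two $d\times d$ integer matrices of length at most $\ell$ can be read off from $O(\ell)$ bits of each entry of the $Q$ factor of a $3d\times2d$ integer matrix of length $O(\ell)$.

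*Proof.* Given $X$ and $Y$, put
$$A=\begin{pmatrix}\tau I&0\\X&I\\Y&0\end{pmatrix},\qquad C=\tau^2I+X^\top X+Y^\top Y.$$
The bottom right block of $Q$ is $-YC^{-1}X^\top R_{22}^{-1}$, where $R_{22}^\top R_{22}=I-XC^{-1}X^\top$. For large $\tau$, both $\tau^2C^{-1}$ and $R_{22}^{-1}$ are within $2^{O(\ell)}\tau^{-2}$ of $I$. With a suitable $\tau=2^{O(\ell)}$, the block multiplied by $-\tau^2$ is within $1/4$ of $YX^\top$. ∎

### 5.3 Exact volume sampling

**Lemma 5.4.** Let $W\in\mathbb Z^{d\times k}$ have rank $k$ and length at most $\ell$. In $\tilde O(d^\omega\ell)$ expected operations one can sample a $k$-set $\mathcal K$ with probability exactly $\det(W_{\mathcal K,:})^2/\det(W^\top W)$.

*Proof.* This distribution is the determinantal process with kernel $M=W(W^\top W)^{-1}W^\top$. It is sampled by the following elimination [14, 16]. At step $j$, include $j$ with probability equal to the current pivot. If $j$ is excluded, subtract 1 from that pivot. Then eliminate. The pivots used are almost surely nonzero.

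The kernel has an $(O(d),O(\ell))$-realization. Run Algorithm 1 without $X$, traversing the tree depth first from left to right. After finishing a child, subtract 1 from the diagonal entry of $K_{11}$ in its parent's realization for each index that it excluded. This adds at most one bit to the length, so the cost analysis is unchanged. ∎

## 6. Leverage scores algorithms

### 6.1 A modular orthogonalizer

Replace $A$ by the columns in its rank profile. This does not change $H$, and it makes $G$ nonsingular. Put
$$\tilde H=\zeta AG^{-1}A^\top .$$
By Theorem 3.2, $\tilde H$ has the same range as $H$, and its nonzero eigenvalues lie in $[1.1^{-2},0.9^{-2}]$. Thus $\|H-\tilde H\|\le1/4$ and $\|I-\tilde H\|\le1$.

**Lemma 6.1.** Given $G$, a preprocessing step of cost $\tilde O(d^\omega(\ell+q))$ achieves the following. Let $Y$ have entries in $2^{-q}\mathbb Z$ and $k\le d$ columns, each of norm at most $2\sqrt n$. Then $\tilde HY$ can be computed with entrywise error $2^{-q}$, and with entries in $2^{-q}\mathbb Z$, in
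$$\tilde O\big((k\,\mathtt{nnz}(A)+\min\{kd^2,d^\omega\})(\ell+q)\big)$$
operations.

*Proof.* Apply Lemma 4.2 with $K=G$, $X=\zeta A$ and $X'=2^qA^\top Y$. The product $XK^{-1}X'=2^q\tilde HY$ has entries of modulus $O(2^q\sqrt n)$. So both parameters of that lemma can be taken to be $O(\ell+q)$. Compute $\Phi$ once, and evaluate $X\Phi X'$ from right to left. ∎

Now iterate $Y_{j+1}=Y_j-\tilde HY_j$, using Lemma 6.1. Rounding errors are not amplified, because $\|I-\tilde H\|\le1$. The computed iterates satisfy
$$Y_J=(I-H)Y_0+(H-\tilde H)^JY_0+\Delta_J,\tag{6.1}$$
where each column of $\Delta_J$ has norm at most $J\sqrt n\,2^{-q}$.

### 6.2 Estimating all leverage scores

**Theorem 6.2.** Let $A$ have any rank, and let $\epsilon\in(0,1)$. W.h.p. one can compute $\operatorname{rank}(A)$ and numbers $\tilde\theta_i$ with $|\tilde\theta_i-\theta_i|\le\epsilon\theta_i$ for all $i$, within either of the bounds
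$$\tilde O\big((\mathtt{nnz}(A)/\epsilon^2+d^\omega)\,\ell\big),\qquad\tilde O\big((\mathtt{nnz}_2(A)+d^\omega)(\ell+\log(1/\epsilon))\big).$$

*Proof.* Restrict $A$ to its column rank profile. Its rows remain nonzero integer vectors, so
$$\theta_i\ge\|A_{i,:}\|^2/\|A\|^2\ge16^{-\ell}.\tag{6.2}$$

For the second bound, form $A^\top A$ with $O(\mathtt{nnz}_2(A))$ integer operations. Apply Lemma 4.2 with $K=A^\top A$, with $X$ equal to row $i$ of $A$, and with $X'=X^\top$. Since $\theta_i\le1$, we may take $t=2$. By (6.2), it suffices to take $q=O(\ell+\log(1/\epsilon))$. Row $i$ uses $\mathtt{nnz}(A_{i,:})^2$ entries of $\Phi$.

For the first bound, let $k=\Theta(\epsilon^{-2}\log n)$. If $k>d$, then $\mathtt{nnz}_2(A)\le k\,\mathtt{nnz}(A)$, and the second bound suffices.

Otherwise, follow [7, 19] and draw a uniform $\Pi\in\{\pm1\}^{n\times k}$. The Johnson–Lindenstrauss lemma for sign matrices [1] gives, w.h.p. for all $i$,
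$$\big|\,\|e_i^\top H\Pi\|^2-k\theta_i\big|\le\tfrac\epsilon4k\theta_i .$$
Run the iteration from $Y_0=\Pi$, and return $\tilde\theta_i=\|e_i^\top(\Pi-Y_J)\|^2/k$. Since $(H-\tilde H)^J=H(H-\tilde H)^J$, equation (6.1) gives
$$\|e_i^\top(\Pi-Y_J-H\Pi)\|\le\sqrt{nk}\,\big(\sqrt{\theta_i}\,4^{-J}+J2^{-q}\big).$$
By (6.2), the right side is at most $\frac\epsilon8\sqrt{k\theta_i}$ for some $J=O(\log(n/\epsilon))$ and $q=O(\ell+\log(1/\epsilon))$. This proves the error bound, and Lemma 6.1 gives the cost. ∎

### 6.3 Rank estimation and column subset selection

In this subsection $A$ keeps all its columns. We use randomized power iteration [11] in exact arithmetic, followed by Theorem 5.1.

**Theorem 6.3.** Let $r=\operatorname{rank}(A)$. In $\tilde O((\mathtt{nnz}(A)+d^\omega)\ell)$ operations one can compute, w.h.p., numbers $\tilde\sigma_j\in[\sigma_j(A)/2,\,2\sigma_j(A)]$ for all $j\le r$.

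At the same cost, for any given $k\le r$, one can select a set $\mathcal K$ of $k$ columns. For every $\delta\in(0,1)$, with probability at least $1-\delta-1/n$,
$$\sigma_k(A_{:,\mathcal K})\ge\frac{\sigma_k(A)}{\rho},\qquad\rho=2\sqrt{1+k(d-k)/\delta}.$$

*Proof.* Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $G$. Then $\sqrt{\lambda_j/\zeta}$ lies between $0.9\,\sigma_j(A)$ and $1.1\,\sigma_j(A)$. Let $V_j$ hold the first $j$ orthonormal eigenvectors.

Draw a $d\times r$ probe $\Omega$, and let $\Omega_j$ be its first $j$ columns. By Lemma 3.3, w.h.p. $\sigma_j(V_j^\top\Omega_j)\ge1$ for all $j$. Put $\nu=dD$, so that $\|\Omega\|\le\nu$. Choose $t=O(\log n)$ with $(2\nu^2)^{1/t}\le1.1$. Form $W=G^t\Omega$ exactly. Its length is $O(t\ell)$.

*Singular values.* Let $W=QR$. On the one hand,
$$R_{j,j}\ge\sigma_j(V_j^\top G^t\Omega_j)\ge\lambda_j^t .$$
On the other hand, the vector
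$$y=\Omega_{:,j}-\Omega_{j-1}(V_{j-1}^\top\Omega_{j-1})^{-1}V_{j-1}^\top\Omega_{:,j}$$
is orthogonal to $V_{j-1}$ and has norm at most $2\nu^2$. So $R_{j,j}\le\|G^ty\|\le2\nu^2\lambda_j^t$. Hence $\lambda_j\le R_{j,j}^{1/t}\le1.1\lambda_j$. Theorem 5.1, applied to $W^\top W$, gives all $R_{j,j}^2$. We return $\tilde\sigma_j=(R_{j,j}^{1/t}/\zeta)^{1/2}$, rounded to a few significant bits.

*Columns.* Apply Lemma 5.4 to the first $k$ columns of $W$, and let $Q_k$ be the first $k$ columns of $Q$. For $y=\Omega_kz$ with $z\ne0$, the moments $\mu_i=y^\top G^iy$ form a log-convex sequence. Also $\mu_{2t}\ge\lambda_k^{2t}\|z\|^2$ and $\mu_0\le\nu^2\|z\|^2$. Therefore
$$\mu_{2t}/\mu_{2t-1}\ge(\mu_{2t}/\mu_0)^{1/(2t)}\ge\lambda_k/1.1 .$$

The vectors $w=SAG^{t-1}y$ form a $k$-dimensional space. They satisfy $\|w\|^2=\mu_{2t-1}$. The vector $(SA)^\top w=G^ty$ lies in the range of $Q_k$ and has squared norm $\mu_{2t}$. Writing $C=(Q_k)_{\mathcal K,:}$, we get
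$$\|(SA_{:,\mathcal K})^\top w\|\ge\sigma_k(C)\sqrt{\lambda_k/1.1}\,\|w\|.$$
By Theorem 3.2, it follows that $\sigma_k(A_{:,\mathcal K})\ge\sigma_k(C)\sigma_k(A)/2$.

It remains to use the volume sampling bound [2]. Put $T=(Q_k)_{\mathcal K^c,:}\,C^{-1}$, so that $\|C^{-1}\|^2=1+\|T\|^2$. By Cramer's rule, each squared entry of $T$ is the probability of a set obtained from $\mathcal K$ by one exchange, divided by the probability of $\mathcal K$. Each set has $k(d-k)$ such neighbours, so $\mathbb E\|T\|_F^2\le k(d-k)$. Markov's inequality completes the proof. ∎

Let $A_k$ be a best rank-$k$ approximation of $A$. Combining Theorem 6.3 with the inequality of [18, §2.2] gives
$$|\theta_i(A_k)-\theta_i(A_{:,\mathcal K})|\le\Big(\sqrt{\theta_i(A_k)}+\sqrt{\theta_i(A_{:,\mathcal K})}\Big)\,\rho\,\frac{\sigma_{k+1}(A)}{\sigma_k(A)} .$$
Theorem 6.2 estimates the scores of $A_{:,\mathcal K}$. So a large spectral gap can be located and used in input-sparsity time, however far down the spectrum it lies.

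## 7. Least squares preconditioning

The modular orthogonalizer also serves as a preconditioner in the scheme of Rokhlin and Tygert [17].

**Theorem 7.1.** Let $A$ and $b\in\mathbb Z^n$ have length at most $\ell$, and let $x^*$ minimize $\|Ax-b\|$. W.h.p. one can compute a rational vector $\hat x$ with
$$\|A(\hat x-x^*)\|\le2^{-p}\|Ax^*-b\|$$
in $\tilde O\big((d^\omega+p(\mathtt{nnz}(A)+d^2))(\ell+p)\big)$ operations.

*Proof.* Apply Theorem 3.2 to $(A,\ b)$, and restrict $A$ to its column rank profile. Solve $Gx_0=(SA)^\top Sb$ exactly. Put $r_0=b-Ax_0$ and $\tau=\zeta^{-1/2}\|Sr_0\|$. Then
$$0.9\|r_0\|\le\tau\le1.1\|Ax^*-b\|.$$
The number $\zeta\tau^2=\|Sb\|^2-(Sb)^\top SAx_0$ can be computed exactly within the stated cost. If it is zero, return $x_0$.

Otherwise, choose an integer $e$ with $1/2\le2^e\tau\le1$. Then $|e|=O(d\ell)$. The vector $y=2^er_0$ has norm less than 2. Since $A$ is an integer matrix,
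$$y=8\,\big\langle\langle2^{e-3}b\rangle-A\langle2^{e-3}x_0\rangle\big\rangle .$$
This formula gives a $q$-bit approximation $y_0$ of $y$, while applying $A$ only to numbers with $O(\ell+q)$ bits.

Run $J$ steps of the iteration of Section 6.1 from $y_0$. With one more exact solve, form
$$\hat x=x_0+2^{-e}\zeta\,G^{-1}A^\top\sum_{j<J}y_j .$$
Telescoping the iteration and using (6.1), we obtain
$$2^e(b-A\hat x)=y-\tilde H\sum_{j<J}y_j=(I-H)y+O\big(4^{-J}+J\sqrt n\,2^{-q}\big).$$
Here $(I-H)y=2^e(b-Ax^*)$, and this vector has norm at least $1/2.2$. Take $J=O(p)$ and $q=O(p+\log n)$. Lemma 6.1 gives the cost. ∎

## 8. Related work

Sketching algorithms for leverage scores are developed in [7] and reach input-sparsity time in [4, 15]. Rank revealing methods are added in [18]. Demmel, Dumitriu and Holtz [6] give stable factorizations in matrix multiplication time, but Section 2.1 shows that a backward error guarantee needs high precision to control the forward error. Ghadiri, Peng and Vempala [9] give the closest bit complexity analysis of input-sparsity regression. Their bound is linear in $\log\kappa$. It measures the error relative to $\|Hb\|$, and its $d^\omega$ term, unlike ours, does not grow with $p$.

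On the exact side, we rely on the solver of Storjohann [20] and, essentially, on Theorem 3.1 of Birmpilis, Labahn and Storjohann [3]. The fact that all but a few invariant factors are short is a standard device [8, 21]. Recursions that trade dimension for degree are known for polynomial matrices [13], and they suggested the shape of Algorithm 1. To the best of our knowledge, Theorems 4.3 and 5.1 are new, as is the use of the fractional inverse as an orthogonalizer.

## 9. Conclusions

We have shown that forward-accurate QR, Cholesky and LU factorizations of integer matrices cost essentially no more than matrix multiplication, whatever the conditioning. Leverage scores, rank estimation, column subset selection and least squares keep their input-sparsity running times when bit operations are counted.

The results concern exactly given input, and they do not make an ill-conditioned problem less sensitive to noise in the data. They also leave the spectral gap in the bound of [18] for $\theta_i(A_k)$. The algorithms are randomized and have not been implemented, and the branching factor in Algorithm 1 is large.

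Two questions remain. The first is whether the same bit complexity holds for leverage scores with row weights of unbounded range. The second is whether it holds for elimination with partial pivoting.
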